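\documentclass[11pt]{amsart}
\usepackage[a4paper,text={146mm,235mm},centering]{geometry}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assertion}[theorem]{Assertion}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}
\def\bK{\mathbb{K}}\def\bT{\mathbb{T}}
\def\cA{\mathcal{A}}\def\cC{\mathcal{C}}\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}\def\cK{\mathcal{K}}\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}\def\cS{\mathcal{S}}\def\cW{\mathcal{W}}
\def\rhot{\rho^{(2)}}\def\osig{\bar\sigma^{(2)}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hom}{Hom}

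\begin{document}

\title[Satellites do not generate the solvable filtration]
{Winding number zero satellites do not generate the solvable filtration of knot concordance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how much of the knot concordance group can be reached from the unknot by satellite operations of winding number zero, the standard source of knots deep in the Cochran--Orr--Teichner filtration $\{\cF_n\}$. We prove that for every $n\ge2$ the group $\cF_n/\cF_{n.5}$ has infinite rank modulo all such operations, with no restriction on the patterns, the companions or the number of operations. In particular, winding number zero satellites with slice patterns do not generate the group of algebraically slice knots. The result persists if one also allows arbitrary patterns with companions of bounded genus, and it holds in both the topological and smooth categories. The proof compares $L^2$-signatures over an infinite family of quotients of a solvable group by central lines.
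\end{abstract}

\maketitle

\section{Introduction and main results}

Much of what is known about the knot concordance group beyond its abelian invariants has been learned from satellite knots. Let $\cC$ be the topological knot concordance group, and let
\[
\cdots\subset\cF_{n.5}\subset\cF_n\subset\cdots\subset\cF_1\subset\cF_{0.5}\subset\cF_0\subset\cC
\]
be the solvable filtration of Cochran, Orr and Teichner~\cite{COT}. The term $\cF_{0.5}$ is the group $\cA$ of algebraically slice knots. Elements of infinite order in $\cF_n/\cF_{n.5}$ were found for $n=2$ in \cite{COT,COT2}, and for all $n\ge2$ by Cochran and Teichner~\cite{CT}. Cochran, Harvey and Leidy proved that these quotients have infinite rank~\cite{CHL}. The knots in these papers, and in further work such as \cite{CK,CHL2,Cha}, are obtained by tying knots into a slice knot along null-homologous curves. That is, they arise from satellite operations of winding number zero. These operations are also central to the proposal of \cite{CHL2} that concordance has a fractal structure. See \cite{Ray} for a survey.

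In this paper we show that this construction, even in full generality, misses a subgroup of infinite rank at every level $n\ge2$.

\subsection{Generation by satellites}

For a pattern $P\subset S^1\times D^2$ and a knot $J$, write $P(J)$ for the satellite knot. Let $U$ be the unknot. Define
\[
\cS=\bigl\langle\,[P(J)]-[P(U)] \bigm| P\text{ has winding number zero, $J$ is any knot}\,\bigr\rangle\subset\cC .
\]
Equivalently, $\cS$ is generated by the winding number zero satellites $P(J)$ for which $P(U)$ is slice. It contains the image of every iterated generalized doubling operator of~\cite{CHL}. A winding number zero operation preserves the Seifert form, so $\cS\subset\cA$.

\begin{question}[Generation by satellites]\label{q:main}\leavevmode
\begin{enumerate}
\item Is $\cS=\cA$?
\item Does $\cS$ contain $\cF_n$ for some $n$?
\item For $n\ge2$, does $\cS\cap\cF_n$ surject onto $\cF_n/\cF_{n.5}$?
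\end{enumerate}
\end{question}

If string links may be tied in instead of knots, the answer to (1) is affirmative. Cochran, Friedl and Teichner showed that every algebraically slice knot arises, up to concordance, from a ribbon knot by string link infection \cite[Proposition~1.7]{CFT}. Whether string links are really needed has been studied by Burke and by Vela, and Question~\ref{q:main} is our formulation of this problem in terms of subgroups. Burke~\cite{Burke} found elements of $\cF_n/\cF_{n.5}$ which are distinct from those given by certain iterated infections by knots. Vela asked whether a fixed number of strands always suffices \cite[Question~1.3]{Vela}, and gave examples which require a prescribed number of strands in a single infection. These results restrict the shape or the number of the operations, whereas Question~\ref{q:main} restricts neither. For a single winding number zero pattern $P$, it is known that $\cC/\langle P(\cC)\rangle$ has infinite rank \cite{HPC,ChaKim}. The topological proof uses classical signatures, which vanish on~$\cA$.

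Our first result answers all three parts in the negative.

\begin{theoremalpha}\label{thm:A}
For every $n\ge2$, the group $\cF_n/\bigl(\cF_{n.5}+(\cS\cap\cF_n)\bigr)$ has infinite rank. In particular, $\cA/\cS$ has infinite rank.
\end{theoremalpha}

\subsection{Companions of bounded genus}

The proof gives more. For $d\ge0$, let $\cS_d\subset\cC$ be the subgroup generated by $\cS$ and all classes $[P(J)]-[P(U)]$ where $J$ has Seifert genus at most $d$ and $P$ is a pattern of \emph{arbitrary} winding number. Thus $\cS_0=\cS$. Taking $P$ to be the core of the solid torus, we see that $\cS_d$ contains all knots of genus at most~$d$.

\begin{theoremalpha}\label{thm:B}
Let $n\ge2$ and $d\ge0$. There are smoothly $n$-solvable knots $K_1,K_2,\ldots$ which are linearly independent in $\cC/(\cS_d+\cF_{n.5})$.
\end{theoremalpha}

\begin{proof}[Proof that Theorem~\ref{thm:B} implies Theorem~\ref{thm:A}]
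The two groups in Theorem~\ref{thm:A} map to $\cC/(\cS_0+\cF_{n.5})$, and both images contain the classes of the~$K_i$.
\end{proof}

Theorem~\ref{thm:B} also shows that $\cF_n/\cF_{n.5}$ is not generated by knots of bounded genus for any $n\ge2$. For the whole concordance group, the corresponding fact is in work of Wang~\cite{Wang}. Since the examples are smooth and the obstructions are topological, both theorems hold for the smooth concordance group as well. We make no claim about patterns of nonzero winding number with companions of unbounded genus.

Sections~\ref{sec:setup}--\ref{sec:signatures} contain the proof of Theorem~\ref{thm:B}. Section~\ref{sec:setup} builds the knots and a 4-manifold, Section~\ref{sec:central} builds a family of coefficient systems, and Section~\ref{sec:signatures} compares their signatures.

\subsubsection*{Ingredients of the proof}

The usual arguments show that a single $L^2$-signature is too large, or is rationally independent of certain other numbers. This does not work modulo $\cS$, because an unknown number of unknown companions contribute to that signature. We instead construct a solvable group with a central subgroup of large rank, and study how $L^2$-signatures change when a line in this subgroup is killed. Each companion is affected only by lines in a proper subspace. Our knots are affected by lines outside any finite union of proper subspaces.

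We use the signature theorem and the higher-order Blanchfield forms of \cite{COT}, and Strebel's lemma~\cite{Strebel}. The 4-manifold in Section~\ref{sec:X} and its duality property follow Cochran, Harvey and Leidy~\cite{CHL}. The use of Fox calculus to find commutators on a fiber surface which survive in a 4-manifold is due to Cochran and Teichner~\cite{CT}, and the use of a finite list fixed in advance is due to Cochran and Kim~\cite{CK}. We also borrow the use of acyclic groups from Chang and Weinberger~\cite{CW}.

\section{The setup for the proof of Theorem~\ref{thm:B}}\label{sec:setup}

We first recall the definitions and results that we need. For a knot $K$, denote its exterior by $E(K)$ and its zero surgery by $M(K)$. The derived series of a group $G$ is denoted by $G^{(k)}$.

\begin{definition}[{\cite[Section~8]{COT}}]\label{def:solvable}
Let $W$ be a compact connected spin 4-manifold with $\partial W=M(K)$ such that $H_1(M(K))\to H_1(W)$ is an isomorphism, and put $\pi=\pi_1(W)$. We call $W$ an \emph{$n$-solution} if there are classes $l_i,l_i'\in H_2(W;\Z[\pi/\pi^{(n)}])$ which project to a basis of $H_2(W)$, such that the equivariant intersection and self-intersection forms vanish on the $l_i$, and $l_i\cdot l_j'=\delta_{ij}$. It is an \emph{$n.5$-solution} if moreover the $l_i$ lift to classes in $H_2(W;\Z[\pi/\pi^{(n+1)}])$ on which these forms vanish. A knot is \emph{$h$-solvable} if it has an $h$-solution, and $\cF_h$ consists of the classes of such knots.
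\end{definition}

A group is \emph{PTFA} if it has a finite normal series with torsion-free abelian quotients. If $\Gamma$ is PTFA, then $\Q\Gamma$ is an Ore domain, and its skew field of fractions $\cK(\Gamma)$ is flat over it \cite[Proposition~2.5]{COT}. We use the following consequences of Strebel's lemma; see \cite{Strebel} and \cite[Sections~2 and~4]{COT}.

\begin{enumerate}[label=(P\arabic*)]
\item\label{P:rank} Let $\Gamma\to\Gamma'$ be an epimorphism of PTFA groups. The rank over $\cK(\Gamma)$ of a matrix with entries in $\Q\Gamma$ is at least the rank of its image over $\cK(\Gamma')$. In particular, $\dim H_k(Y;\cK(\Gamma))\le b_k(Y)$ for a finite complex $Y$ over~$\Gamma$.
\item\label{P:acyclic} Let $Y$ be $M(K)$, a slice disk exterior for $K$, or an $n$-solution for $K$. Suppose that $\pi_1(Y)\to\Gamma$ is nontrivial on the meridian and $\Gamma$ is PTFA. In the first two cases $H_*(Y;\cK(\Gamma))=0$. In the third, $\dim H_2(Y;\cK(\Gamma))=b_2(Y)$.
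\end{enumerate}

For a compact oriented 4-manifold $Y$ over a countable group $\Gamma$, let $\osig_\Gamma(Y)=\sign^{(2)}_\Gamma(Y)-\sign(Y)$ be the $L^2$-signature defect. It equals the sum of the Cheeger--Gromov invariants $\rhot$ of the boundary components, and it is additive under gluing along boundary components. The following properties are standard; see \cite[Section~5]{COT}, \cite{CW} and \cite[Section~2]{CHL}.

\begin{enumerate}[label=(R\arabic*)]
\item\label{R:ind} $\rhot(M,\psi)$ is unchanged when $\psi$ is composed with an injective homomorphism.
\item\label{R:zero} If $\Gamma$ is PTFA and $H_2(\partial Y;\cK(\Gamma))\to H_2(Y;\cK(\Gamma))$ is onto, then $\sign^{(2)}_\Gamma(Y)=0$.
\item\label{R:abelian} Let $H$ be a Hermitian matrix over $\Z[\Z^s]$, and let $\phi\colon\Z^s\to\Gamma$ be a homomorphism. The $L^2$-signature of $\phi(H)$ is the Haar average of $\sign\omega(H)$ over the unitary characters $\omega$ of $\Z^s$ which are trivial on $\ker\phi$.
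\end{enumerate}

\begin{theorem}[{\cite[Theorem~4.2]{COT}}]\label{thm:COT}
If $W$ is an $n.5$-solution and $\Gamma$ is a PTFA group with $\Gamma^{(n+1)}=1$, then $\osig_\Gamma(W)=0$ for every homomorphism $\pi_1(W)\to\Gamma$.
\end{theorem}

\subsection{Construction of the knots $K_i$}\label{sec:knots}

Fix $n\ge2$ and $d\ge0$. Put $s=2d+3$, and choose $g\ge n+s$ such that $2g+1$ is prime. Let $R$ be the $(2,2g+1)$ torus knot, and put $m=4g+2$. Let $\Pi=\pi_1(E(R))$, and let $\mu\in\Pi$ be a meridian.

The knot $R$ is fibered of genus $g$, and its Alexander polynomial is the $m$th cyclotomic polynomial. The regular Seifert fiber of $E(R)$ is central and has slope $m$ on the boundary. Hence
\begin{equation}\label{eq:central}
\mu^m\text{ is central in }\pi_1(M(R)).
\end{equation}

Let $\cW_1$ be a standard basis of the free group $\Pi^{(1)}$, which is the fundamental group of the fiber. Define finite sets $\cW_k\subset\Pi^{(k)}$ by
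\[
\cW_{k+1}=\{uwu^{-1}w^{-1}\mid u,w\in\cW_k\}.
\]
Fix $x\in\cW_1$. Let $\cE\subset\Pi^{(n)}$ be the finite set of elements
\begin{equation}\label{eq:eta}
\eta(w,j)=\prod_{k=0}^{m-1}\mu^k\,x^jwx^{-j}\,\mu^{-k}\qquad(w\in\cW_n,\ 0\le j<m).
\end{equation}

Let $p_i$ be the $i$th prime, and put $f_i(z)=p_iz-(2p_i-1)+p_iz^{-1}$. Then $f_i(e^{2\pi\sqrt{-1}\theta})=1-4p_i\sin^2\pi\theta$. This function has a unique zero $\alpha_i$ in $(0,\frac12)$. It is positive for $|\theta|<\alpha_i$ and negative for $\alpha_i<|\theta|\le\frac12$.

\begin{lemma}\label{lem:alpha}
The numbers $1,\alpha_1,\alpha_2,\ldots$ are linearly independent over $\Q$.
\end{lemma}

\begin{proof}
We must show that the numbers $\omega_i=e^{2\pi\sqrt{-1}\alpha_i}$ are multiplicatively independent. We have $\omega_j+\omega_j^{-1}=2-1/p_j$. So an extension to $\overline\Q$ of the $p_i$-adic valuation is nonzero on $\omega_i$, and zero on $\omega_j$ for $j\ne i$.
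\end{proof}

The polynomial $f_i(z_1)\cdots f_i(z_s)$ is symmetric and has augmentation $1$. So it can be written as $1+\sum_e c_e(z^e+z^{-e}-2)$, with $c_e\in\Z$ and $e$ in a finite subset of $\Z^s$. For each tuple $\beta=(\eta_1,\ldots,\eta_s)\in\cE^s$, put $\beta^e=\eta_1^{e_1}\cdots\eta_s^{e_s}$ and
\[
q_{i,\beta}=1+\sum_e c_e\bigl(\beta^e+(\beta^e)^{-1}-2\bigr)\in\Z[\Pi^{(n)}].
\]
This element is self-conjugate and has augmentation $1$. In any quotient in which the $\eta_j$ commute, it becomes $f_i(\eta_1)\cdots f_i(\eta_s)$. Set
\[
H(q)=\begin{bmatrix}1-q&q\\ q&q^2-q\end{bmatrix},\qquad \mathbf H_i=\bigoplus_{\beta\in\cE^s}H(q_{i,\beta}).
\]
The matrix $H(1)$ is the standard hyperbolic matrix. For real $q$ we have $\det H(q)=-q(q^2-q+1)$, and the upper left entry is positive when $q\le0$. Therefore
\begin{equation}\label{eq:signH}
\sign H(q)=1-\sgn q\qquad(q\in\R).
\end{equation}

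We realize $\mathbf H_i$ by the classical clasping construction of Levine~\cite{Levine} and Wall~\cite{Wall}.

\begin{lemma}\label{lem:realize}
There is a link $L_i\subset E(R)$ with the following properties.
\begin{enumerate}
\item In $S^3$, it is isotopic to a split union of Hopf links.
\item Its components are null-homotopic in $E(R)$.
\item Attach zero-framed 2-handles to $E(R)\times[0,1]$ along $L_i\times1$. The cores, together with suitable null-homotopies, form spheres with intersection matrix $\mathbf H_i$ over $\Z\Pi$. The self-intersection of each sphere is a sum of terms $\pm(\gamma-1)$ with $\gamma\in\Pi^{(n)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Begin with one Hopf link for each $\beta$, all in a ball disjoint from $R$. This realizes $\bigoplus H(1)$. The off-diagonal entries of $\mathbf H_i-\bigoplus H(1)$ are sums of terms $\pm(\gamma-1)$ with $\gamma\in\Pi^{(n)}$. Since $\Pi$ is torsion-free, the diagonal entries are sums of terms $\pm(\gamma+\gamma^{-1}-2)$.

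For each term on or above the diagonal, choose an arc in $E(R)$ which represents $\gamma$ and joins the two corresponding components, which may coincide. By an isotopy near the arc, create two parallel fingers of the first component which clasp the second with opposite signs. Next move one of the fingers across $R$, avoiding the rest of the link, until it represents $1\in\Pi$. This is possible because $\mu$ normally generates $\Pi$. All these moves are isotopies of the link in $S^3$, so (1) holds.

Undoing the clasps and retracting the fingers gives a homotopy in $E(R)$ to the original link, which proves (2). Each pair of fingers contributes two intersection points of opposite signs, with group elements $\gamma$ and $1$. This proves~(3).
\end{proof}

Zero surgery on $L_i$ gives $S^3$ again, and turns $R$ into a knot $R_i$. Let $T_i$ be the result of attaching the same handles to $M(R)\times[0,1]$. Then $\partial T_i=M(R_i)\sqcup-M(R)$ and $\pi_1(T_i)=\pi_1(M(R))$. With any coefficients, the intersection form of $T_i$ is the sum of the image of $\mathbf H_i$ and a zero form. Define
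\[
K_i=R_i\mathbin\#-R .
\]

The 4-manifold in Lemma~\ref{lem:realize}(3) is smooth and spin. Its fundamental group is $\Pi$, and its boundary is $E(R_i)\cup-E(R)=M(K_i)$. The spheres form a basis of its second homology. Over $\Z[\Pi/\Pi^{(n)}]$ their intersection matrix is $\bigoplus H(1)$ and their self-intersections vanish. So $K_i$ is smoothly $n$-solvable.

The knot $P(J)\mathbin\#-P(U)$ equals $P'(J)$, where $P'$ is obtained by tying the local knot $-P(U)$ into $P$. The pattern $P'$ has the same winding number as $P$, and $P'(U)$ is slice. Also, our generating set of $\cS_d$ is closed under taking inverses. Theorem~\ref{thm:B} therefore reduces to the following.

\begin{theorem}\label{thm:main}
Let
\[
K=\Bigl(\mathop{\#}_{i}a_iK_i\Bigr)\mathbin\#\Bigl(\mathop{\#}_jP_j(J_j)\Bigr)
\]
be a finite connected sum in which each $P_j(U)$ is slice. Suppose that for each $j$, either $P_j$ has winding number zero or $J_j$ has genus at most $d$. If some $a_i$ is nonzero, then $K$ is not $n.5$-solvable.
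\end{theorem}

\subsection{Construction of a 4-manifold}\label{sec:X}

For the rest of the paper, suppose to the contrary that $K$ has an $n.5$-solution $W$. Discard the indices with $a_i=0$, and put $\epsilon_i=\sgn a_i$. We view $K$ as the sum of the knots $P_j(J_j)$ and, for each $i$, of $|a_i|$ copies each of $\epsilon_iR_i$ and $-\epsilon_iR$.

We use two cases of the standard cobordism for a satellite construction \cite[Section~2]{CHL}. The first is a cobordism $C$ from $M(K)$ to the disjoint union of the zero surgeries on the summands. It is obtained from the products of these zero surgeries with $[0,1]$ by gluing along tubular neighborhoods of meridians.

The second is a cobordism $Y_j$ from $M(P_j(J_j))$ to $M(J_j)$. Take a slice disk exterior for $P_j(U)$. Its boundary contains the axis of the pattern. Glue a tubular neighborhood of the axis to the surgery solid torus at one end of $M(J_j)\times[0,1]$.

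Define
\[
X=W\cup C\cup\Bigl(\bigsqcup_i|a_i|\,(-\epsilon_iT_i)\ \sqcup\ \bigsqcup_jY_j\Bigr).
\]
The boundary of $X$ consists of the manifolds $M(J_j)$ and copies of $\pm M(R)$. By Mayer--Vietoris, $H_1(X)\cong\Z$. It is generated by the meridian of $K$, of any summand of $K$, or of any copy of $R$ in the boundary. The meridian of $J_j$ represents the winding number of $P_j$, up to sign. Put $G=\pi_1(X)$.

\begin{lemma}\label{lem:X}
Let $\Gamma$ be a PTFA quotient of $G$ through which $G\to H_1(X)$ factors, and let $\cK=\cK(\Gamma)$.
\begin{enumerate}
\item $H_2(X;\cK)$ is spanned by the images of $H_2(W;\cK)$, the spheres in the copies of the $T_i$, and the images of the $H_2(M(J_j);\cK)$.
\item $\osig_\Gamma(C)=0$ and $\osig_\Gamma(Y_j)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to homotopy, $C$ is a union of $\cK$-acyclic 3-manifolds along $\cK$-acyclic circles, by \ref{P:acyclic}. So $C$ is $\cK$-acyclic. Since a meridian has infinite order in the homology of each piece, $H_2(C;\Q)$ comes from $\partial C$.

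Let $S^1$ be the meridian of $J_j$. If it is nontrivial in $\Gamma$, then $H_1(S^1;\cK)=0$. Otherwise the coefficient system on $M(J_j)$ is trivial. In both cases $H_1(S^1;\cK)\to H_1(M(J_j);\cK)$ is injective. The slice disk exterior has no second homology over $\cK$, so $H_2(M(J_j);\cK)\to H_2(Y_j;\cK)$ is onto by Mayer--Vietoris. The same argument applies over $\Q$.

Now (2) follows from \ref{R:zero}. The pieces of $X$ are glued along $\cK$-acyclic 3-manifolds, so (1) follows too.
\end{proof}

\section{Higher-order modules and central quotients}\label{sec:central}

Choose one of the copies of a $T_i$ in $X$. Let $M\cong\pm M(R)$ be its end in $\partial X$, and place the base point in $M$. In this section, elements of $\Pi$ are sent to $G$ through $\pi_1(M)$.

Let $G_k$ be the rational derived series of $G$. That is, $G_0=G$, and $G_{k+1}$ is the kernel of $G_k\to H_1(G_k;\Q)$. Then $G^{(k)}\subset G_k$, each $G/G_k$ is PTFA, and $G/G_1=H_1(X)$. For $k\ge1$ put
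\[
B_k=G_k/G_{k+1},\qquad Q_k=G_1/G_k,\qquad \bK_k=\cK(Q_k).
\]
Conjugation makes the torsion-free abelian group $B_k$ a left $\Z[G/G_k]$-module.

Inverting the nonzero elements of $\Q Q_k$ in $\Q[G/G_k]$ gives a skew Laurent polynomial ring $\cR_k=\bK_k[t^{\pm1}]$. It is a principal ideal domain with skew field of fractions $\cK_k=\cK(G/G_k)$; see \cite{COT,Cochran}. If $X_\infty$ denotes the infinite cyclic cover, then
\[
H_1(X;\cR_k)=H_1(X_\infty;\bK_k)=\bK_k\otimes_{\Z Q_k}B_k .
\]
Similarly $H_1(M;\cR_k)=H_1(\Sigma;\bK_k)$, where $\Sigma$ is the closed fiber of $M$. This space has dimension at most $2g$ over~$\bK_k$.

\subsection{Independent classes fixed by the meridian}

The first assertion is an instance of the duality principle of \cite[Theorem~4.4]{COT}, in the form for several boundary components developed in~\cite{CHL}. We include a proof.

\begin{assertion}\label{as:half}
For $1\le k\le n$, the kernel of $H_1(M;\cR_k)\to H_1(X;\cR_k)$ has dimension at most $g$ over~$\bK_k$.
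\end{assertion}

\begin{proof}
We drop the index $k$ from the coefficients. Put $A=H_1(M;\cR)$, and let $A_0$ be the kernel. By \cite[Theorem~2.13]{COT}, the Blanchfield form is nonsingular. Its adjoint is the composition
\[
A\cong H^2(M;\cR)\cong H^1(M;\cK/\cR)\cong\Hom_\cR(A,\cK/\cR)
\]
of Poincar\'e duality, the inverse Bockstein and evaluation.

Consider the classes $l_i,l_i'$ of $W$ together with the spheres in the copies of the $T_i$. Since $k\le n$, they define elements of $H_2(X;\cR)$ whose intersection matrix is invertible over $\cR$. Let $H$ be their span. By \ref{P:acyclic} the $l_i,l_i'$ span $H_2(W;\cK)$. So, by Lemma~\ref{lem:X}, $H_2(X;\cK)$ is spanned by $H$ and classes from $\partial'X:=\partial X\smallsetminus M$.

Let $y\in A_0$, and write $y=\partial a$ with $a\in H_2(X,M;\cR)$. After adding an element of $H$ to $a$, we may assume that $a$ is orthogonal to $H$. The Poincar\'e dual of $a$ lies in $H^2(X,\partial'X;\cR)$. Its image $a^*\in H^2(X;\cR)$ restricts on $M$ to the dual of $y$, up to sign. The class $a^*$ evaluates to zero on $H$ and on classes from $\partial'X$. Hence it vanishes in $H^2(X;\cK)$, and so it is the Bockstein of a class in $H^1(X;\cK/\cR)$. Therefore the Blanchfield pairing with $y$ factors through $H_1(X;\cR)$, and vanishes on~$A_0$.

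Thus $A_0$ injects into $\Hom_\cR(A/A_0,\cK/\cR)$. A finitely generated torsion $\cR$-module is a sum of cyclic modules, so it has the same $\bK$-dimension as its dual. It follows that $2\dim A_0\le\dim A\le2g$.
\end{proof}

For $k=1$, the module $H_1(M;\cR_1)=H_1(\Sigma;\Q)$ is the field $\Q(\zeta_m)$, on which $t$ acts as a primitive $m$th root of unity. It is a simple module of dimension $2g$, so it injects into $B_1\otimes\Q$ by Assertion~\ref{as:half}. In particular,
\begin{equation}\label{eq:distinct}
\text{the elements } x_k:=\mu^kx\mu^{-k}\ \ (0\le k<m)\text{ are distinct in }B_1=Q_2 .
\end{equation}

\begin{assertion}\label{as:span}
For $1\le k\le n$, the image of $\cW_k$ spans a subspace of dimension at least $g-k$ in $\bK_k\otimes B_k$.
\end{assertion}

\begin{proof}
For $w\in\Pi^{(1)}$, let $Dw\in\Z[\Pi^{(1)}]^{2g}$ be the vector of its Fox derivatives with respect to $\cW_1$. Let $r_k$ be the dimension of the span of $\{Dw\mid w\in\cW_k\}$ in~$\bK_k^{2g}$.

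An element $w\in\cW_k$ is trivial in $Q_k$, and $Dw$ is the cellular 1-cycle which represents it in $H_1(\Sigma;\bK_k)$. Since $\Sigma$ has a single 2-cell, these homology classes span a subspace of dimension at least $r_k-1$. By Assertion~\ref{as:half}, their images in $\bK_k\otimes B_k$ span a subspace of dimension at least $r_k-1-g$. So it suffices to prove that $r_k\ge2g-k+1$.

Clearly $r_1=2g$. Suppose the inequality holds for some $k<n$. Since $g-k>0$, some $u\in\cW_k$ is nontrivial in $B_k\subset Q_{k+1}$. By \ref{P:rank}, the vectors $Dw$ with $w\in\cW_k$ span a subspace of dimension at least $r_k$ over $\bK_{k+1}$. The elements of $\cW_k$ commute in $Q_{k+1}$, so
\[
D(uwu^{-1}w^{-1})=(1-w)\,Du+(u-1)\,Dw\quad\text{in }\bK_{k+1}^{2g}.
\]
Here $u-1$ is invertible. Hence each $Dw$ with $w\in\cW_k$ lies in the span of $Du$ and the vectors associated with $\cW_{k+1}$. This gives $r_{k+1}\ge r_k-1$.
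\end{proof}

From now on we write $B=B_n$, $Q=Q_n$ and $\bK=\bK_n$.

\begin{assertion}\label{as:eta}
There are $\eta_1,\ldots,\eta_s\in\cE$ whose classes in $B$ are fixed by $\mu$ and are linearly independent in $\bK\otimes B$.
\end{assertion}

\begin{proof}
By \eqref{eq:central}, conjugation by $\mu$ permutes the factors in \eqref{eq:eta} cyclically in $\pi_1(M)$. So $\mu$ fixes the class in $B$ of every element of $\cE$. Moreover,
\[
[\eta(w,j)]=\sum_{k=0}^{m-1}x_k^{\,j}\cdot[\mu^kw\mu^{-k}]\quad\text{in }B.
\]
Since $n\ge2$, the group $Q$ surjects onto $Q_2$. Over the commutative field $\bK_2$, the Vandermonde matrix $(x_k^{\,j})_{0\le j,k<m}$ is invertible by \eqref{eq:distinct}. By \ref{P:rank} it is invertible over $\bK$. Therefore $[w]$ lies in the $\bK$-span of the classes $[\eta(w,j)]$. By Assertion~\ref{as:span}, the span of $\cE$ has dimension at least $g-n\ge s$.
\end{proof}

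\subsection{A family of groups indexed by lines}

Let $I\subset B\otimes\Q$ be the $\Q Q$-submodule generated by $\eta_1,\ldots,\eta_s$. By Assertion~\ref{as:eta}, it is free on these elements. Let $\varepsilon\colon I\to\Q^s$ be the augmentation in each coordinate. The group $G/G_n$ is generated by $Q$ and $\mu$, and $\mu$ fixes each $\eta_j$. So $I$ is invariant under $G$, and
\begin{equation}\label{eq:invariant}
\varepsilon(\gamma\cdot y)=\varepsilon(y)\qquad(\gamma\in G,\ y\in I).
\end{equation}

\begin{definition}
For a linear subspace $\ell\subset\Q^s$, let
\[
N_\ell=B\cap\varepsilon^{-1}(\ell),\qquad \Gamma_\ell=(G/G_{n+1})/N_\ell .
\]
Let $Z=(B\cap I)/N_0\subset\Gamma_0$.
\end{definition}

By \eqref{eq:invariant}, $N_\ell$ is normal and $Z$ is central in $\Gamma_0$. The map $\varepsilon$ identifies $Z$ with a subgroup of $\Q^s$ containing $\Z^s$, and
\begin{equation}\label{eq:quotient}
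\Gamma_\ell=\Gamma_0/(Z\cap\ell).
\end{equation}
The group $B/N_\ell$ is torsion-free. So $\Gamma_\ell$ is PTFA, $\Gamma_\ell^{(n+1)}=1$, and $G\to H_1(X)$ factors through $\Gamma_\ell$. In particular, Theorem~\ref{thm:COT} and Lemma~\ref{lem:X} apply to every~$\Gamma_\ell$.

The next assertion is the only place where the hypothesis on $P_j$ and $J_j$ is used.

\begin{assertion}\label{as:small}
For each $j$, the intersection of $Z$ with the image of $\pi_1(M(J_j))$ in $\Gamma_0$ spans a proper subspace $V_j$ of $\Q^s$.
\end{assertion}

\begin{proof}
Join $M(J_j)$ to the base point by a path. This selects a component $\widetilde M$ of its preimage in $X_\infty$. Suppose that $\gamma_1,\ldots,\gamma_r\in\pi_1(M(J_j))$ map to linearly independent elements of $Z$. Then they lie in $G_n$, and their classes lie in $B\cap I$. Their coordinates form an $r\times s$ matrix over $\Q Q$ whose augmentation has rank $r$. By \ref{P:rank} and Assertion~\ref{as:eta}, these classes are linearly independent in $\bK\otimes B=H_1(X_\infty;\bK)$. They come from $H_1(\widetilde M;\bK)$, so
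\[
r\le\dim_\bK H_1(\widetilde M;\bK).
\]

If $P_j$ has winding number zero, then $\widetilde M\cong M(J_j)$. In this case $r\le b_1(M(J_j))=1$ by~\ref{P:rank}.

Otherwise $\widetilde M$ is the infinite cyclic cover of $M(J_j)$, and $J_j$ has genus at most $d$. We claim that $\dim H_1(\widetilde M;\bK)\le2d$. This is a form of the genus bound of Cochran~\cite{Cochran}, and it follows from an argument of Milnor~\cite{Milnor}. By \ref{P:acyclic}, the finitely generated module $H_1(M(J_j);\cR_n)$ is torsion. So its summand $H_1(\widetilde M;\bK)$ is finite dimensional, and is carried by a compact subset of $\widetilde M$. A lift $F$ of a capped-off Seifert surface of genus at most $d$ cuts $\widetilde M$ into two halves. By translating the compact subset, we see that each half carries all of $H_1(\widetilde M;\bK)$. By Mayer--Vietoris, $H_1(F;\bK)\to H_1(\widetilde M;\bK)$ is onto. This proves the claim.

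In both cases $r<2d+3=s$.
\end{proof}

\section{Computing and comparing $L^2$-signatures}\label{sec:signatures}

We now compute $\osig_{\Gamma_\ell}(X)-\osig_{\Gamma_0}(X)$, for a line $\ell$, in two ways. A computation on the boundary shows that it vanishes for generic $\ell$. A computation in the interior will show that it does not always do so.

\subsection{The boundary terms}

\begin{lemma}\label{lem:torus}
The invariant $\rhot(M(R),\psi)$ has the same value for all epimorphisms $\psi$ from $\pi_1(M(R))$ through which the abelianization factors.
\end{lemma}

\begin{proof}
The manifold $M(R)$ has a circle action without fixed points. Its regular orbit is $h=\mu^m$. It has three exceptional orbits $e_1,e_2,e_3$, which satisfy $e_k^{m_k}=h$ for $(m_1,m_2,m_3)=(2,2g+1,m)$. The complement of invariant tubular neighborhoods of the $e_k$ is the product of a pair of pants with $S^1$.

Let $\psi_\nu\colon\pi_1(M(R))\to\Delta_\nu$, for $\nu=0,1$, be two such epimorphisms. Put $A_\nu=\Delta_\nu/\langle\psi_\nu(h)\rangle$. The quotient map and the abelianization give an embedding $\Delta_\nu\hookrightarrow A_\nu\times\Z$. The image of $e_k$ in $A_\nu$ has order exactly $m_k$, since this holds in the further quotient $\Z/m$. Form the graph of groups with vertex groups $A_0$ and $A_1$, and three edges which identify the two images of $\langle e_k\rangle$. Its fundamental group $A$ contains $A_0$ and $A_1$. Embed $A$ in a countable acyclic group $A^+$ \cite{BDH}.

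Let $Y\subset M(R)\times[0,1]$ be the union of collars of the two ends and invariant neighborhoods of the three annuli $e_k\times[0,1]$. Then $\partial Y$ consists of the two ends and $F\times S^1$, where $F$ is a closed surface of genus two and $S^1$ is the regular orbit. Van Kampen's theorem gives a map $\pi_1(Y)\to A$. Together with the map to $H_1(M(R)\times[0,1])=\Z$, it defines
\[
\pi_1(Y)\longrightarrow A^+\times\Z .
\]
On the two ends this restricts to $\psi_0$ and $\psi_1$, followed by embeddings. It sends the regular orbit to the central element $(1,m)$.

Since $H_2(A^+\times\Z)=0$, the surface $F$ bounds a compact oriented 3-manifold $O$ over $A^+\times\Z$. As $(1,m)$ is central, the homomorphism extends over $Y^+=Y\cup(O\times S^1)$. The intersection form of $Y$ is zero because $Y\subset M(R)\times[0,1]$, and $O\times S^1$ has an orientation reversing diffeomorphism. So $\sign Y^+=0$.

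The circle action extends over $Y^+$, and every orbit has infinite order in $A^+\times\Z$. Thus $Y^+$ is built from finitely many equivariant cells $S^1\times D^k$, each of which is $L^2$-acyclic. It follows that $Y^+$ is $L^2$-acyclic, and its $L^2$-signature vanishes. By \ref{R:ind}, $\rhot(M(R),\psi_0)=\rhot(M(R),\psi_1)$.
\end{proof}

Let $\ell$ be a line which lies in none of the subspaces $V_j$ of Assertion~\ref{as:small}. By \eqref{eq:quotient}, the image of $\pi_1(M(J_j))$ in $\Gamma_0$ injects into $\Gamma_\ell$. So, by \ref{R:ind}, $M(J_j)$ has the same $\rhot$-invariant over $\Gamma_0$ and over $\Gamma_\ell$. By Lemma~\ref{lem:torus}, the same holds for the remaining components of $\partial X$. Hence
\begin{equation}\label{eq:boundary}
\osig_{\Gamma_\ell}(X)=\osig_{\Gamma_0}(X).
\end{equation}

\subsection{Averages over subtori}

Let $\bT=(\R/\Z)^s$ be the character group of $\Z^s$. For a primitive vector $v\in\Z^s$, let $\bT_v=\{\theta\in\bT\mid v\cdot\theta=0\}$. Put $\chi_i(\theta)=\sgn f_i(e^{2\pi\sqrt{-1}\theta})$ for $\theta\in\R/\Z$. Define
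\[
\Psi_i(v)=\int_{\bT_v}\prod_{j=1}^s\chi_i(\theta_j)-\int_{\bT}\prod_{j=1}^s\chi_i(\theta_j),
\]
where the integrals are taken with respect to Haar probability measures. For $y\in\R^s$, put
\[
S(y)=\sum_{k\ne0}\ \prod_{j=1}^s\frac{\sin2\pi ky_j}{\pi k}.
\]
The function $S$ is periodic under $\Z^s$ and odd in each variable.

\begin{lemma}\label{lem:fourier}\leavevmode
\begin{enumerate}
\item If $v$ is primitive and all $v_j\ne0$, then $\Psi_i(v)=\dfrac{2^s\,S(\alpha_iv)}{v_1\cdots v_s}$.
\item If all $y_j\ne0$ and $\|y\|_1:=\sum_j|y_j|<\frac12$, then $S(y)$ is nonzero and has the sign of $y_1\cdots y_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The characters of $\bT$ which are trivial on $\bT_v$ are the multiples of $v$. So, for a trigonometric polynomial $\chi$,
\[
\int_{\bT_v}\prod_j\chi(\theta_j)=\sum_{k\in\Z}\prod_j\widehat\chi(kv_j).
\]
The Fej\'er means of $\chi_i$ are bounded by $1$ and converge to $\chi_i$ at every point. Also $\widehat{\chi_i}(k)=2\sin(2\pi k\alpha_i)/\pi k$ for $k\ne0$. By dominated convergence on both sides, the formula holds for $\chi=\chi_i$. The term $k=0$ is the integral over $\bT$, and the other terms give~(1).

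(2) We may assume that all $y_j>0$. Let $\kappa$ be the convolution on $\R$ of the indicator functions of the intervals $[-y_j,y_j]$. It is continuous, nonzero, and supported in $(-\frac12,\frac12)$. It is even and nonincreasing on $[0,\infty)$, because convolution with the indicator function of a symmetric interval preserves these two properties. As a function on $\R/\Z$, its $k$th Fourier coefficient for $k\ne0$ is the $k$th term of $S(y)$. Its Fourier series converges absolutely, so
\[
S(y)=\kappa(0)-\int_{-1/2}^{1/2}\kappa>0.\qedhere
\]
\end{proof}

\subsection{The interior terms and the choice of a line}

By a \emph{block} $b$ we mean a pair consisting of a copy of some $T_i$ in $X$ and a tuple $\beta\in\cE^s$. We write $i(b)$ for the index $i$. Join each copy of a $T_i$ to the base point by a path, using the constant path for the copy chosen in Section~\ref{sec:central}. The entries of $\beta$ then lie in $G_n$, so they define a homomorphism
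\[
\phi_b\colon\Z^s\longrightarrow B/N_0\subset\Gamma_0 .
\]
Let $\bT(b,\ell)\subset\bT$ be the group of characters which are trivial on the kernel of the composition $\Z^s\to\Gamma_0\to\Gamma_\ell$.

By Theorem~\ref{thm:COT} and Lemma~\ref{lem:X}, the signature defects of $W$, $C$ and the $Y_j$ over $\Gamma_\ell$ vanish. Also $\sign T_i=0$. So \ref{R:abelian} and \eqref{eq:signH} give, for every subspace $\ell$,
\begin{equation}\label{eq:interior}
\osig_{\Gamma_\ell}(X)=-\sum_b\epsilon_{i(b)}\int_{\bT(b,\ell)}\Bigl(1-\prod_{j=1}^s\chi_{i(b)}(\theta_j)\Bigr).
\end{equation}

Let $V_b\subset\Q^s$ be the span of $Z\cap\phi_b(\Z^s)$. Call $b$ \emph{active} if $V_b=\Q^s$. There is at least one active block, namely the copy chosen in Section~\ref{sec:central} together with the tuple from Assertion~\ref{as:eta}.

If $b$ is not active and the line $\ell$ does not lie in $V_b$, then $\bT(b,\ell)=\bT(b,0)$ by~\eqref{eq:quotient}.

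Suppose that $b$ is active. Then $\phi_b$ is injective, and $\phi_b^{-1}(Z)$ has finite index in $\Z^s$. Since $B/(B\cap I)$ is torsion-free, the whole image of $\phi_b$ lies in $Z\subset\Q^s$. Thus $\phi_b$ is given by an invertible rational matrix. Let $A_b$ be a positive multiple of its inverse which has integer entries. For a primitive vector $v\in\Z^s$, write
\[
A_bv=c_b\,v^{(b)},\qquad\text{with $c_b$ a positive integer and $v^{(b)}$ primitive.}
\]
Multiplying by the adjugate of $A_b$ shows that $c_b$ divides $\det A_b$. For $\ell=\Q v$, the kernel of $\Z^s\to\Gamma_\ell$ is generated by $v^{(b)}$. So $\bT(b,0)=\bT$ and $\bT(b,\ell)=\bT_{v^{(b)}}$.

Combining \eqref{eq:boundary} and \eqref{eq:interior}, we obtain
\begin{equation}\label{eq:final}
\sum_{b\text{ active}}\epsilon_{i(b)}\,\Psi_{i(b)}\bigl(v^{(b)}\bigr)=0
\end{equation}
for every primitive $v$ which lies in no $V_j$ and in no $V_b$ with $b$ inactive. We call such a vector \emph{generic}.

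\begin{assertion}\label{as:vector}
There is a generic $v$ for which every term of \eqref{eq:final} is positive.
\end{assertion}

\begin{proof}
Consider the finite collection of nonzero linear forms on $\R^s$ which consists of the rows of the matrices $A_b$ and, for each of the proper subspaces excluded above, one form vanishing on it. For large $\tau$, each of these forms has a constant nonzero sign on the open cone
\[
\cO=\{u\in\R^s\mid u_1>0,\ u_{j+1}>\tau u_j\text{ for }1\le j<s\},
\]
namely the sign of its last nonzero coefficient. Choose a nonempty open box $O_1\times\cdots\times O_s\subset\cO$ so close to the origin that $\|A_bu\|_1<\frac12$ for all $u$ in the box and all active $b$. Let $\delta$ be a positive common multiple of the integers $\det A_b$.

Only finitely many indices $i$ occur in $K$. By Lemma~\ref{lem:alpha} and Kronecker's theorem, the tuples $(\epsilon_i\alpha_ik)_i$ are dense in $\prod_i\R/\delta\Z$ as $k$ runs over any infinite arithmetic progression of positive integers. So we can choose positive integers $v_1,\ldots,v_s$, one after another, such that
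\[
\epsilon_i\alpha_iv_j\in O_j+\delta\Z\quad\text{for all $i$ and $j$},
\]
and such that $v_j>\tau v_{j-1}$ and $v_j\equiv1\pmod{v_1}$ for $j\ge2$. The vector $v=(v_1,\ldots,v_s)$ is primitive and lies in $\cO$. So it is generic.

Let $b$ be active, and put $i=i(b)$. There is a point $u$ in the box with $\alpha_iv\equiv\epsilon_iu$ modulo $\delta\Z^s$. Since $c_b$ divides $\delta$,
\[
\alpha_iv^{(b)}\equiv\epsilon_i\,A_bu/c_b\pmod{\Z^s}.
\]
Both $u$ and $v$ lie in $\cO$. So the coordinates of $A_bu/c_b$ and of $v^{(b)}$ are nonzero, and corresponding coordinates have the same sign. Since $s$ is odd, Lemma~\ref{lem:fourier} gives
\[
\epsilon_i\,\Psi_i\bigl(v^{(b)}\bigr)=\frac{2^s\,S(A_bu/c_b)}{v^{(b)}_1\cdots v^{(b)}_s}>0.\qedhere
\]
\end{proof}

Since there is at least one active block, Assertion~\ref{as:vector} contradicts \eqref{eq:final}. So $K$ has no $n.5$-solution. This proves Theorem~\ref{thm:main}, and with it Theorems~\ref{thm:B} and~\ref{thm:A}.

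\end{document}
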